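# The neutral curve of the Blasius boundary layer at large Reynolds number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all unstable and neutral eigenvalues of the Orr–Sommerfeld equation for the Blasius profile, for every wave number $\alpha>0$ and every large Reynolds number $R$. There are exactly two neutral wave numbers, $\alpha_-\asymp R^{-1/4}$ and $\alpha_+\asymp R^{-1/10}$, and we identify both constants. Between them there is exactly one unstable eigenvalue. It is simple and crosses the real axis transversally at $\alpha_\pm$. All other wave numbers are stable. The long-wave part of the result holds, without concavity or analyticity, for smooth profiles with $U''(y)\sim-by^k$ at the wall, $b>0$. The upper branch is then $\alpha_+\asymp R^{-1/(2k+6)}$.

## 1. Introduction

Let $(U(y),0)$ be a shear flow in $y>0$. Perturbations with stream function $e^{i\alpha(x-ct)}\phi(y)$, $\alpha>0$, solve the Orr–Sommerfeld problem

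$$(U-c)\Delta\phi-U''\phi+\frac{i}{\alpha R}\Delta^2\phi=0,\qquad \phi\in H^4(0,\infty),\qquad \phi(0)=\phi'(0)=0,\tag{1.1}$$

where $\Delta=\partial_y^2-\alpha^2$. An eigenvalue $c$ is *unstable* if $\operatorname{Im}c>0$ and *neutral* if $\operatorname{Im}c=0$. In the notation of [CWZ], $R=\nu^{-1/2}$.

### Known results

The formal theory of Tollmien, Schlichting and Lin [Lin, DR] predicts instability exactly between two neutral branches. The lower branch is $\alpha\asymp R^{-1/4}$. The upper branch is $\alpha\asymp R^{-1/6}$ if $U''(0)<0$, and $\alpha\asymp R^{-1/10}$ for the Blasius profile. The following has been proved.

- Grenier, Guo and Nguyen [GGN] constructed unstable modes between these scales for analytic profiles, including the Blasius profile.
- Chen, Wu and Zhang [CWZ] proved that neutral modes exist at the scales $R^{-1/4}$ and $R^{-1/6}$ when $U''(0)<0$, using only four derivatives of $U$. They do not prove that the neutral points are unique, and they leave the upper branch of the Blasius profile open.
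- For analytic concave profiles and small $\alpha$, Bian and Grenier [BG] obtained a single unstable mode between branches $\alpha_-\sim C_-R^{-1/4}$ and $\alpha_+\sim C_+R^{-1/6}$. The exponent $1/10$ is mentioned in a remark. As reported in [BGI], they also obtained simplicity and upper-branch transversality for strictly concave or convex profiles.
- For plane Poiseuille flow, Li, Wang and Zhang [LWZ] proved uniqueness of both branches, simplicity and transversality. Almog and Helffer [AH] proved stability of symmetric channel flows outside the Tollmien–Schlichting range.

### Results

Our basic hypothesis is the following.

**(H1)** $U\in C^\infty([0,\infty))$, $U(0)=0$, $\lambda:=U'(0)>0$, and $U>0$ on $(0,\infty)$. For some $\gamma>0$ and all $j\ge0$, $|\partial_y^j(U-1)|\le C_je^{-2\gamma y}$. For some $b>0$ and some integer $k\ge0$, $U''(y)=-by^k+O(y^{k+1})$ as $y\to0$.

Put

$$a(z)=\operatorname{Ai}(-e^{i\pi/6}z),\qquad I(z)=\int_0^\infty a(z-x)\,dx,\qquad K(z)=\frac{ia'(z)}{I(z)} .$$

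Lemma 3.1 shows that exactly one real $z_*$ satisfies $\kappa_*:=K(z_*)\in[0,\infty)$, and that $z_*,\kappa_*>0$. The classical numerical values $z_*\approx2.297$ and $\kappa_*\approx1.00$ are not used.

**Theorem 1 (long waves).** *Assume (H1) and fix $0<\sigma<1/(2k+6)$. There are $c_0,n_0,R_0>0$ and real-analytic functions $\alpha_-(R)<\alpha_+(R)$ such that the following holds for $R\ge R_0$ and $n_0/R\le\alpha\le R^{-\sigma}$.*

*(a) The half-disc $\{|c|\le c_0,\ \operatorname{Im}c\ge0\}$ contains no eigenvalue if $\alpha\notin[\alpha_-,\alpha_+]$. If $\alpha\in[\alpha_-,\alpha_+]$, it contains exactly one eigenvalue $c(\alpha,R)$. This eigenvalue is algebraically simple, and it is real if and only if $\alpha=\alpha_\pm$.*

*(b) As $R\to\infty$,*

$$\alpha_-=\Big(\frac{\kappa_*^3\lambda^5}{R}\Big)^{1/4}\big(1+O(\alpha_-^{1/2})\big),\qquad 
\alpha_+=\Big(\frac{\lambda^{4k+11}}{2\pi^2b^2R}\Big)^{\frac1{2k+6}}\big(1+O(\alpha_+^{1/2})\big).$$

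*Moreover $R\alpha_-'/\alpha_-\to-1/4$ and $R\alpha_+'/\alpha_+\to-1/(2k+6)$.*

*(c) Both crossings are transversal:*

$$\partial_\alpha\operatorname{Im}c\,\big|_{\alpha_-}\to\frac4{3\lambda}\operatorname{Im}\frac1{K'(z_*)}>0,\qquad 
\partial_\alpha\operatorname{Im}c\,\big|_{\alpha_+}\sim-\frac{(k+3)\pi b}{\lambda^{2k+4}}\,\alpha_+^{k+1}.$$

*(d) There is $\theta\in(0,1)$ such that, for each $B>1$ and all large $R$, $c(\alpha,R)$ continues as a simple eigenvalue to $[\theta\alpha_-,B\alpha_+]$. It has $\operatorname{Im}c<0$ outside $[\alpha_-,\alpha_+]$. If $\alpha/\alpha_-\to\infty$ and $\alpha\le B\alpha_+$, then $c\sim\alpha/\lambda$ and*

$$\alpha\operatorname{Im}c=\frac{\lambda^{3/2}}{\sqrt{2R}}\Big(1-(\alpha/\alpha_+)^{k+3}+o(1)\Big).$$

The global result uses two more hypotheses.

**(H2)** $U''<0$ on $(0,\infty)$. The functions $(U'/(1-U))^{\pm1}$, $(U''/(1-U))^{\pm1}$ and $U'''/(1-U)$ grow at most polynomially as $y\to\infty$. The function $g=(U-1)/U''$ satisfies $\limsup_{y\to\infty}g''<2$.

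**(H3)** With $V=U'''/U'$ and $w=2\max(-V',0)/U'$, one has $\int_0^\infty y(1-U)w\,dy<1$.

**Theorem 2 (all wave numbers and wave speeds).** *Assume (H1)–(H3). For all large $R$, Theorem 1(a) holds for every $\alpha>0$, with the half-disc replaced by the whole half-plane $\operatorname{Im}c\ge0$. Without (H3), the same holds for $\alpha\ge n_0/R$ with $n_0$ large.*

**Corollary 3.** *Let $U=f'$ be the Blasius profile, where $f'''+\frac12ff''=0$, $f(0)=f'(0)=0$, $f'(\infty)=1$. For large $R$, problem (1.1) has an unstable eigenvalue if and only if $\alpha_-<\alpha<\alpha_+$, where*

$$\alpha_-\sim\kappa_*^{3/4}\lambda^{5/4}R^{-1/4},\qquad \alpha_+\sim\big(8\lambda^{15}/\pi^2\big)^{1/10}R^{-1/10},\qquad\lambda=f''(0).$$

*This eigenvalue is unique and simple, and it crosses the real axis transversally at $\alpha_\pm$. There are no other neutral modes.*

To our knowledge, three things are new:

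1. The upper branch for every $k\ge1$, and in particular for the Blasius profile ($k=2$).
2. The classification on the half-line for all $\alpha>0$ and all $c$ with $\operatorname{Im}c\ge0$.
3. For $k=0$, uniqueness, transversality and the sharp constants without analyticity or concavity.

We assume more derivatives than [CWZ], and $R_0$ is not explicit.

### Method and credits

The splitting into slow and fast modes and the Reynolds-stress jump at the critical layer are classical [Lin, DR]. The splitting was made rigorous in [GGN] by a Rayleigh–Airy iteration. We replace that iteration by one weighted pointwise estimate, and we compute the small imaginary part of the dispersion function directly from the Reynolds stress.

Wave speeds near $1$ are excluded using Arnold's energy–Casimir functional; see [GS] for its use with viscosity. Very long waves are excluded by applying Kato's inequality to the good unknown of the Prandtl equation from [AWXY, MW].

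## 2. Basic identities

Put

$$\delta=(\alpha R)^{-1/3},\quad d=\lambda^{-1/3}\delta,\quad L=\log(1/\delta),\quad\omega=\Delta\phi,\quad\mathcal A=U-c+i\delta^3\Delta .$$

The differential equation in (1.1) is $\mathcal A\omega=U''\phi$. A *decaying solution* is an $H^4$ solution of this equation, with no boundary condition imposed. Unmarked integrals and $L^2$ norms are over $(0,\infty)$. We write $\langle z\rangle=1+|z|$ and $|\nabla\phi|^2=|\phi'|^2+\alpha^2|\phi|^2$. The symbol $\eta'$ denotes small positive constants.

Suppose $\operatorname{Im}c>-\alpha/R$ or $\operatorname{Re}c<1$. The operator in (1.1), from $H^4\cap H_0^2$ to $L^2$, is then a compact perturbation of the invertible operator with $U\equiv1$. By analytic Fredholm theory and (2.3) below, the eigenvalues in this set are isolated. Their total multiplicity in a relatively compact open subset is locally constant in $(\alpha,R)$ while none lies on its boundary.

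The characteristic roots at infinity are $\pm\alpha$ and $\pm(\alpha^2+i\delta^{-3}(1-c))^{1/2}$, and none is imaginary. So the decaying solutions form a two-dimensional space and decay exponentially.

Define the pressure $p$ and the Reynolds stress $\tau$ as follows. The formulas for their derivatives follow from the equation.

$$\begin{aligned}p&=(U-c)\phi'-U'\phi+i\delta^3\omega', & p'&=\alpha^2\big((U-c)\phi+i\delta^3\omega\big),\\ \tau&=\operatorname{Im}(\phi'\bar\phi), & \tau'&=\operatorname{Im}(\omega\bar\phi).\end{aligned}\tag{2.1}$$

For an eigenfunction, multiply (1.1) by $\bar\phi$ and integrate. With $E=\int|\nabla\phi|^2$,

$$E\operatorname{Im}c+\delta^3\|\omega\|^2=\int U'\tau,\qquad(1-\operatorname{Re}c)E=\int(1-U)|\nabla\phi|^2-\tfrac12\int U''|\phi|^2.\tag{2.2}$$

Here $\|\omega\|^2=\|\phi''\|^2+2\alpha^2\|\phi'\|^2+\alpha^4\|\phi\|^2$. We have $|\phi|^2\le yE$, $|\tau|\le y^2\|\omega\|^2$ and $\int|\tau|\le\alpha^{-3}\|\omega\|^2$. So there is $C_0=C_0(U)\ge1$ such that every eigenvalue with $\operatorname{Im}c\ge0$ satisfies

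$$|c|\le C_0,\qquad\delta\le C_0,\qquad\alpha\delta\le C_0.\tag{2.3}$$

Under (H2) we have $U'>0$ and $U<1$, and (2.2) also gives $\operatorname{Re}c<1$.

## 3. The Tietjens function

We use standard formulas for Airy functions [DLMF, Chapter 9]. The function $a$ solves $a''=-iza$. Let

$$J(z)=\int_0^\infty xa(z-x)\,dx=zI-ia',\qquad q=a'/a,\qquad P=a/I,\qquad T=J/I .$$

Then $J'=I$, $I'=a$, and

$$K=iqP=z-T,\qquad P'=P(q-P),\qquad T'=1-PT .$$

The classical Tietjens function is $T(z)/z$.

We quote a result of Romanov [Rom], restated in [CLWZ, Lemma 8.1]: *the function $A_0(z)=\int_{e^{i\pi/6}z}^{\infty}\operatorname{Ai}$ has no zeros in $\operatorname{Im}z\le0$, and $\operatorname{Re}(A_0'/A_0)<0$ there.* Since $I(z)=e^{-i\pi/6}A_0(-z)$, this says that $I\neq0$ and $\operatorname{Re}P>0$ for $\operatorname{Im}z\ge0$. Also $\operatorname{Re}q>0$ there, because

$$a'(z)\overline{a(z)}=\int_0^\infty\big(|a'(z-x)|^2-i(z-x)|a(z-x)|^2\big)\,dx.\tag{3.1}$$

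As $z\to\infty$ in $-\pi/12\le\arg z\le13\pi/12$, each of $q$, $P$ and $1/T$ equals

$$e^{-i\pi/4}z^{1/2}\big(1+O(|z|^{-3/2})\big).\tag{3.2}$$

By continuity and Cauchy's estimates, in a half-plane $\operatorname{Im}z\ge-\eta'$ we have

$$\operatorname{Re}q\asymp|q|\asymp\operatorname{Re}P\asymp|P|\asymp\langle z\rangle^{1/2},\qquad|T^{(j)}|\le C_j\langle z\rangle^{-1/2-j},\qquad K\ne0.\tag{3.3}$$

The next lemma replaces the usual appeal to tables or graphs of the Tietjens function.

**Lemma 3.1.** *There is exactly one real $z_*$ with $K(z_*)\in[0,\infty)$. It satisfies $z_*>0$, $K(z_*)>0$ and $\operatorname{Im}K'(z_*)<0$.*

*Proof.* Throughout the proof $z$ is real.

**Step 1: the first crossing.** By (3.1), $|a|^2\operatorname{Im}q=-\int_{-\infty}^zx|a|^2dx$. Together with (3.2), this shows that $\operatorname{Im}q$ changes sign exactly once, from $+$ to $-$, at some $z_1>0$. Next,

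$$(\operatorname{Im}P)'=(\operatorname{Re}q-2\operatorname{Re}P)\operatorname{Im}P+\operatorname{Re}P\operatorname{Im}q,\qquad P(0)=3\operatorname{Ai}(0)e^{i\pi/6}.$$

After multiplication by a positive integrating factor, $\operatorname{Im}P$ increases on $[0,z_1]$ and strictly decreases afterwards. By (3.2), there is $z_2>z_1$ such that $\operatorname{Im}P>0$ on $[0,z_2)$ and $\operatorname{Im}P<0$ on $(z_2,\infty)$.

Now $\arg K=\pi/2+\arg q+\arg P$, with $|\arg q|,|\arg P|<\pi/2$. For $z\le z_2$, one of $\arg q$ and $\arg P$ is nonnegative, so $\arg K\in(0,3\pi/2)$. For $z\ge z_2$ we get $\operatorname{Re}K>0$. Also $\operatorname{Im}T(z_2)=-\operatorname{Im}K(z_2)<0$.

By (3.2), $\operatorname{Im}T$ has a first zero $z_*>z_2$. There $0\le\operatorname{Im}T'=T|\operatorname{Im}P|$, so $T(z_*)\ge0$. If $T(z_*)=0$, then $T'(z_*)=1$ and $\operatorname{Im}T''(z_*)=|\operatorname{Im}P|>0$. This would make $\operatorname{Im}T$ positive just before $z_*$. Hence $T(z_*)>0$ and $\operatorname{Im}K'(z_*)<0$.

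It remains to prove that $\operatorname{Im}T>0$ for $z>z_*$.

**Step 2: $z_*<z\le(6\pi)^{1/3}$.** Since $|a|$ increases, $|\operatorname{Im}q(x)|\le x^2/2$ for $x\ge z_1$. On $[z_2,z]$ the phase $\arg I=\arg a-\arg P$ strictly decreases. Its total decrease is

$$\int_{z_2}^z|\operatorname{Im}q|+\arg P(z)<z^3/6\le\pi.$$

So $\operatorname{Im}(I(x)/I(z))>0$ for $z_*\le x<z$. The claim follows from

$$T(z)=T(z_*)\frac{I(z_*)}{I(z)}+\int_{z_*}^z\frac{I(x)}{I(z)}\,dx .$$

**Step 3: $z^3\ge6\pi$.** We show the equivalent inequality $\operatorname{Im}(z/K)>0$. The Scorer-type function $H(z)=\int_0^\infty e^{is^3/3-zs}ds$ solves $H''+izH=i$. Hence

$$I=i(a'H-aH')+e^{-i\pi/6}.\tag{3.4}$$

Indeed, both sides have derivative $a$. At $z=0$ one has $I=e^{-i\pi/6}/3$ and $a'H=-aH'=e^{i\pi/3}/3$.

The substitution $u=s^3/3$ writes $\operatorname{Im}H$ as the integral of $\sin u$ against a positive decreasing function. So $\operatorname{Im}H>0$. Also $-z^2H'=1+r_2$, where $|r_2|\le z^2\int\frac{s^4}{3}e^{-zs}ds=8/z^3$.

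Put $\xi=z^{3/2}$ and $t=\sqrt2\,\xi/3$. We claim that

$$a=\frac{e^{5\pi i/24}e^{t-it}}{2\sqrt\pi\,z^{1/4}}(1+r_0),\qquad a'=\frac{z^{1/4}e^{-\pi i/24}e^{t-it}}{2\sqrt\pi}(1+r_1),$$

$$|r_0|,|r_1|\le\frac{0.2}{\xi}+\Big(1+\frac{0.2}\xi\Big)e^{-2t}.$$

To see this, use $a(z)=e^{i\pi/3}\operatorname{Ai}(iz)+e^{-i\pi/3}\operatorname{Ai}(e^{-i\pi/6}z)$. By the Laplace integral for the Bessel functions $K_{1/3}$ and $K_{2/3}$, the ratios of $\operatorname{Ai}(x)$ and $\operatorname{Ai}'(x)$ to their leading asymptotic terms are

$$\frac1{\Gamma(1+n)}\int_0^\infty e^{-s}s^{n}\Big(1+\frac s{2\zeta}\Big)^{n}ds,\qquad \zeta=\tfrac23x^{3/2},$$

with $n=-1/6$ and $n=1/6$ respectively. Here $|\arg\zeta|\le3\pi/4$, so $|1+s/(2\zeta)|\ge2^{-1/2}$. The ratios therefore differ from $1$ by at most $\frac5{72}2^{7/12}/|\zeta|$ and $\frac7{72}2^{5/12}/|\zeta|$. Both numbers are below $0.2/\xi$, which proves the claim.

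Insert these formulas into (3.4). Since $\operatorname{Im}H>0$, we get $\xi\operatorname{Im}(z/K)>\operatorname{Im}X_1+\operatorname{Im}X_2$, where

$$X_1=e^{i\pi/4}\frac{(1+r_0)(1+r_2)}{1+r_1},\qquad X_2=2\sqrt\pi\,\xi^{3/2}e^{-t}\,\frac{e^{i(t-5\pi/8)}}{1+r_1}.$$

We have $\xi>4.34$ and $t>2.046$. So $|r_0|,|r_1|<0.07$ and $|r_2|<0.43$. The arguments of $1+r_0$ and $1+r_1$ are below $0.08$ in modulus, and that of $1+r_2$ is below $0.45$. Thus $\operatorname{Im}X_1>0$.

If $t\le5$, then $t-5\pi/8\in(0.082,3.04)$, so $\operatorname{Im}X_2>0$ as well.

If $t=5+x$ with $x\ge0$, then $|r_0|,|r_1|<0.02$ and $|r_2|<0.072$. This gives $|X_1-e^{i\pi/4}|<0.12$, so $\operatorname{Im}X_1>0.58$. The function $2\sqrt\pi\xi^{3/2}e^{-t}$ is below $0.83$ at $t=5$, and its logarithmic derivative in $t$ is at most $-0.7$. Since $\arg X_2\in(0,\pi+x)$,

$$\operatorname{Im}X_2\ge-0.85\,xe^{-0.7x}>-0.45 .$$

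So the sum is positive in both cases. ∎

## 4. Estimates for the operator $\mathcal A$

Fix $c_0\in(0,1/2)$ so that $\{U\le2c_0\}$ is an interval containing $0$ on which $U'\ge\lambda/2$. Call $c$ *regular* in either of two cases:

1. $|c|\le c_0$ and $\operatorname{Im}c\ge-\eta_0\delta$, where $\eta_0>0$ is a small constant.
2. (H2) holds and $c\in[-C_0,c_1]$, where $c_1<1$ is fixed.

In this section $c$ is regular, $\delta$ is small and $\alpha\delta\le C_0$. Constants depend only on $U$ and $c_1$. Define $y_c$ by $U(y_c)=\max(\operatorname{Re}c,0)$, and put

$$\rho=|U-c|+\delta,\qquad\ell=(\delta^3/\rho)^{1/2},\qquad\ell_0=\ell(0).$$

Then $U'(y_c)\asymp1$, $|U-c|\gtrsim\min(|y-y_c|,1)$, and $\delta^{3/2}\lesssim\ell\le\delta\le\rho$.

**Lemma 4.1.** *There are $\eta,C>0$ with the following property. Let $m>0$ be bounded and locally Lipschitz, with $|m'|\le\eta m/\ell$. Let $f$ be continuous with $|f|\le\rho m$, and let $|\beta|\le m(0)$. Then $\mathcal A\omega=f$, $\omega(0)=\beta$ has a unique bounded solution, and*

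$$|\omega|+\ell|\omega'|+\ell^2|\omega''|\le Cm .$$

*Proof.* First let $\operatorname{Im}c\ge0$. The equation is

$$\omega''=\big(\alpha^2+i\delta^{-3}(U-c)\big)\omega-i\delta^{-3}f,$$

so $\frac12(|\omega|^2)''\ge\alpha^2|\omega|^2-\delta^{-3}|f||\omega|$. The maximum principle gives uniqueness. It also gives existence, by solving on $[0,n]$ with $\omega(n)=0$ and letting $n\to\infty$.

By adding a positive constant to $m$ and later sending it to $0$, we may assume $\sup|\omega|/m<\infty$. Suppose the bound $|\omega|\le Cm$ fails. Then there is a sequence of examples with

$$\eta,\delta\to0,\qquad\sup\frac{|\omega|}m=1,\qquad\sup\frac{|f|}{\rho m}+\frac{|\beta|}{m(0)}\to0 .$$

Choose $y_n$ with $|\omega(y_n)|\ge m(y_n)/2$. Put $\ell_n=\ell(y_n)$ and $v_n(x)=\omega(y_n+\ell_nx)/m(y_n)$. Since $\rho(y_n+\ell_nx)\le(1+C|x|)\rho(y_n)$, the ratio $m(y_n+\ell_nx)/m(y_n)$ tends to $1$ locally uniformly. Moreover

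$$v_n''=Q_nv_n+o(1),\qquad Q_n(x)=\ell_n^2\alpha^2+i\,\frac{U(y_n+\ell_nx)-c}{\rho(y_n)}.$$

Along a subsequence, $Q_n$ tends to an affine function $Q$ with $\operatorname{Re}Q\ge0$. We have $Q\not\equiv0$. Indeed $|Q_n(0)|\ge|U(y_n)-c|/\rho(y_n)$. If this tends to $0$, then $\ell_n/\rho(y_n)\to1$ and $y_n-y_c\to0$, so $Q'\neq0$.

The limit $v$ satisfies $v''=Qv$, $|v|\le1$ and $|v(0)|\ge1/2$. It is defined either on $\mathbb R$, or on a half-line at whose endpoint it vanishes. Since $(|v|^2)''\ge2|v'|^2$, the function $|v|^2$ is bounded and convex. On a half-line this forces $v=0$. On $\mathbb R$ it forces $v'=0$, and then $v=0$ because $Q\not\equiv0$. This is a contradiction.

The bound on $\omega''$ follows from the equation. The bound on $\omega'$ follows by interpolation on $[y,y+\ell(y)]$. Finally, the case $-\eta_0\delta\le\operatorname{Im}c<0$ follows from the real case by a Neumann series, because $|\operatorname{Im}c|\le\eta_0\rho$. ∎

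The lemma also applies, with a larger constant, to products of fixed powers of $\rho$, of $|c|+\rho$ and of $e^{-y}$, provided the product is bounded. To see this, replace $\rho$ by the comparable function $\rho+M\delta$ with $M$ large. It also applies to sums of admissible weights and to

$$m_f(y)=\exp\Big(-\eta\int_0^y\ell^{-1}\Big).$$

This weight satisfies

$$m_f(s)\le m_f(y)e^{-\eta(s-y)/\delta}\quad(s\ge y),\qquad m_f(y)\le e^{-\eta'y/\ell_0}.\tag{4.1}$$

The second bound holds because $\rho\gtrsim\rho(0)$ on at least half of every interval $[0,y]$.

**Lemma 4.2 (wall layer).** *Let $\omega_b$ be the bounded solution of $\mathcal A\omega_b=0$, $\omega_b(0)=1$, and let $z=(c+i\delta^3\alpha^2)/(\lambda d)$. Then*

$$|\omega_b|+\ell|\omega_b'|\lesssim m_f,\qquad\Big|\omega_b-\frac{a(z-y/d)}{a(z)}\Big|\lesssim\delta^{1/2}e^{-\eta'y/\ell_0},\qquad\Big|\int e^{-\alpha y}\omega_b\Big|\gtrsim\ell_0 .$$

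*If $\alpha\le1$, one may take $z=c/(\lambda d)$ instead.*

*Proof.* The first bound is Lemma 4.1. Let $\omega_a=a(z-y/d)/a(z)$. We have $d\langle z\rangle^{-1/2}\asymp\ell_0$, so (3.3) gives $|\omega_a|\le e^{-\eta'y/\ell_0}$. Also

$$\mathcal A\omega_a=(U-\lambda y)\omega_a=O(\ell_0^2)=O(\delta\rho).$$

The second choice of $z$ adds an error $O(\delta^3)$. Lemma 4.1 with a constant weight gives $|\omega_b-\omega_a|\lesssim\delta$. The geometric mean of this bound and the exponential bounds is the second claim.

For the third claim, put $s=\alpha d\lesssim1$. By (3.3), $|I(z-x)|\le e^{-\eta'x}|I(z)|$ for $x\ge0$. Hence

$$\Big|\int e^{-sx}a(z-x)\,dx\Big|=\Big|I(z)-s\int e^{-sx}I(z-x)\,dx\Big|\ge\frac{\eta'}{s+\eta'}|I(z)| .$$

So $|\int e^{-\alpha y}\omega_a|\gtrsim d/|P(z)|\asymp\ell_0$, and the second claim finishes the proof. ∎

The next lemma has an error term that retains the vanishing of $U''$ at the wall. This is what makes degenerate profiles accessible.

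**Lemma 4.3 (Reynolds stress).** *Let $c\ge\delta$ be real, and put $h=c+\rho\asymp\min(c+y,1)$. Let $\phi$ be a decaying solution with $|\phi|\le h$, $|\phi'|\le1$ and $|\omega|\le h/\rho+Mm_f$, where $M\ge1$. Then*

$$\Big|\tau(0)+\pi\frac{U''(y_c)}{U'(y_c)}|\phi(y_c)|^2\Big|\lesssim(1+\alpha^2)(\delta c^{k+1}+\delta^2)+M\int m_f|\phi| .$$

*Proof.* For real $x$ let $S(x)=i\int_0^\infty e^{-ixt-t^3/3}dt$. Integration by parts gives $xS+iS''=1$ and $|S^{(j)}|\lesssim\langle x\rangle^{-1-j}$. It follows that $|\operatorname{Im}S|\lesssim\langle x\rangle^{-4}$. Fourier inversion gives $\int_{\mathbb R}\operatorname{Im}S=\pi$.

Put $d_c=\delta U'(y_c)^{2/3}$ and $\Theta=d_c^{-1}S((U-c)/d_c)$. Using $|U'-U'(y_c)|\lesssim\rho$, we find

$$|\Theta|\lesssim\rho^{-1},\quad|\Theta'|\lesssim\rho^{-2},\quad|\operatorname{Im}\Theta|\lesssim\delta^3\rho^{-4},\quad|\mathcal A\Theta-1|\lesssim(1+\alpha^2)\delta^3\rho^{-2}.$$

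By (H1), $|U^{(2+j)}|\lesssim h^{k-j}e^{-\gamma y}$ for $j=0,1,2$. So $f=U''\phi$ satisfies

$$|f|+|f'|\lesssim h^ke^{-\gamma y},\qquad|f''|\lesssim(1+\alpha^2)h^k\rho^{-1}e^{-\gamma y}+Mm_f .$$

Now $\mathcal A(f\Theta-\omega)=f(\mathcal A\Theta-1)+i\delta^3(2f'\Theta'+f''\Theta)$, and $|(f\Theta-\omega)(0)|\lesssim M$. Lemma 4.1 gives

$$|\omega-f\Theta|\lesssim(1+\alpha^2)\delta^3h^k\rho^{-3}e^{-\gamma y}+Mm_f .$$

Since $h^{k+1}\lesssim c^{k+1}+\rho$, we have

$$\int\delta^3h^{k+1}\rho^{-3}e^{-\gamma y}\lesssim\delta c^{k+1}+\delta^2.\tag{4.2}$$

Therefore $-\tau(0)=\operatorname{Im}\int\omega\bar\phi$ equals $\int U''|\phi|^2\operatorname{Im}\Theta$, up to the stated error.

Write $U''|\phi|^2=G_cU'+r$, where $G_c=U''(y_c)|\phi(y_c)|^2/U'(y_c)=O(c^{k+2})$. Then $r(y_c)=0$ and $|r|+|r'|\lesssim h^{k+1}e^{-\gamma y}$. So $|r|\lesssim\rho h^{k+1}e^{-\gamma y}$, and (4.2) bounds the contribution of $r$. Finally,

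$$\int U'\operatorname{Im}\Theta=\int_{-c/d_c}^{(1-c)/d_c}\operatorname{Im}S=\pi+O\big((\delta/c)^3\big),$$

and $c^{k+2}(\delta/c)^3\le\delta c^{k+1}$. ∎

## 5. The dispersion function

In this section $c$ is regular, $\delta$ is small, and $\alpha\le\delta^\sigma$ for a fixed $\sigma>0$. Constants may also depend on $\sigma$. Put

$$z=\frac c{\lambda d},\qquad\kappa=\frac\alpha{\lambda^2d}=\lambda^{-5/3}\alpha^{4/3}R^{1/3}.$$

Define

$$\mathcal G\omega(y)=\int_y^\infty\frac{\sinh\alpha(s-y)}\alpha\,\omega(s)\,ds,\qquad\mathcal L\omega=\big(\mathcal A\omega-U''\mathcal G\omega,\ \omega(0)\big),$$

so that $\Delta\mathcal G\omega=\omega$. For a weight $m$, let $X_m$ be the space of $C^2$ functions with finite norm $\sup(|\omega|+\ell|\omega'|+\ell^2|\omega''|)/m$. Let $Y_m$ be the space of pairs $(f,\beta)$, with $f$ continuous, with finite norm $\sup|f|/(\rho m)+|\beta|/m(0)$.

**Lemma 5.1.** *There is a function $\mu$ with $1\le\mu\lesssim1+L(y_c-y)_+$ such that $\mathcal L:X_m\to Y_m$ has a uniformly bounded inverse for both $m=m_f$ and $m=m_s:=e^{-(\alpha+\gamma)y}\mu/\rho$. Moreover,*

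$$|\omega|\le m_s\quad\Longrightarrow\quad|\mathcal G\omega|\lesssim\mu e^{-(\alpha+\gamma)y},\quad|(\mathcal G\omega)'|\lesssim L.$$

*Proof.* By Lemma 4.1, it suffices to show that $U''\mathcal G$ is a small perturbation. If $|\omega|\le m_f$, then (4.1) gives $|\mathcal G\omega|\lesssim\delta^2m_f\le\delta\rho m_f$. So the perturbation has norm $O(\delta)$.

For $m_s$, let $A$ be a large constant and let $\mu$ solve the Volterra equation

$$\mu(y)=1+A\int_y^\infty(s-y)e^{-\gamma s}\frac{\mu(s)}{\rho(s)}\,ds .$$

Then $\mu$ decreases and $|\mu'|/\mu\le CAL$. So, for small $\delta$, Lemma 4.1 applies to $m_s$ with a constant independent of $A$. If $|\omega|\le m_s$, then

$$|\mathcal G\omega|\le e^{-\alpha y}(\mu-1)/A,\qquad\text{hence}\qquad|U''\mathcal G\omega|\le CA^{-1}\rho m_s.$$

We fix $A$ large enough for the Neumann series to converge.

It remains to bound $\mu$. For $s\ge y\ge y_c$ we have $(s-y)/\rho(s)\lesssim1+s-y$. Gronwall's inequality gives $\mu-1\lesssim e^{-\gamma y}$ for $y\ge y_c$. For $0\le x\le y_c$, Taylor's formula gives

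$$\mu(y_c-x)\lesssim1+Lx+x\int_0^x\frac{\mu(y_c-s)}{s+\delta}\,ds .$$

So $n(x)=\mu(y_c-x)/(1+Lx)$ satisfies

$$n(x)\lesssim1+\int_0^x\Big(1+\frac1{L(s+\delta)}\Big)n(s)\,ds.$$

Gronwall's inequality gives $n\lesssim1$. Finally, $|(\mathcal G\omega)'|\le\int e^{-\gamma s}\mu/\rho\lesssim L$. ∎

**The fast mode.** Let $\omega_f=\mathcal L^{-1}(0,1)\in X_{m_f}$ and $\phi_f=\mathcal G\omega_f$. Then $\omega_f=\omega_b+O(\delta m_f)$. Lemma 4.2 gives

$$\phi_f(0)=d^2\frac{J(z)}{a(z)}+O(\delta^{1/2}\ell_0^2),\qquad\phi_f'(0)=-d\frac{I(z)}{a(z)}+O(\delta^{1/2}\ell_0).$$

Therefore

$$|\phi_f'(0)|\asymp\ell_0,\qquad\frac{\phi_f(0)}{\phi_f'(0)}=-dT(z)+O(\delta^{1/2}\ell_0).\tag{5.1}$$

**The slow mode.** Let $\phi_0=(U-c)e^{-\alpha y}$, so that $\Delta\phi_0=(U''-2\alpha U')e^{-\alpha y}$. The residual is

$$f_0:=U''\phi_0-\mathcal A\Delta\phi_0=2\alpha U'\phi_0-i\delta^3\Delta^2\phi_0=O\big((\alpha+\delta^3)\rho m_s\big).$$

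Let $\omega_1=\mathcal L^{-1}(f_0,0)\in X_{m_s}$ and $\phi_s=\phi_0+\mathcal G\omega_1$. This is a decaying solution, and

$$\|\omega_1\|_{X_{m_s}}\lesssim\alpha+\delta^3,\qquad\phi_s'(0)=\lambda+O\big(L(\alpha+\delta^3)\big).\tag{5.2}$$

Integrating $p'$ in (2.1) gives $p(0)=-\alpha(1-c)^2+O(\alpha^2)$ for $\phi_s$. Also $\delta^3|\omega_1'(0)|\lesssim(\alpha+\delta^3)L\ell_0$. The definition of $p$ then gives

$$\lambda\phi_s(0)+c\phi_s'(0)=\alpha(1-c)^2+O(\alpha^2+L\alpha\delta+\delta^3).\tag{5.3}$$

**The dispersion function.** As $y\to\infty$, $e^{\alpha y}\phi_s\to1-c\neq0$ and $e^{\alpha y}\phi_f\to0$. So $\phi_s,\phi_f$ form a basis of the decaying solutions. Each is determined by this limit and by $\Delta\phi(0)$, and so does not depend on the weights used. Freezing the weights and perturbing the parameters shows that both are holomorphic in $c$ and real-analytic in $(\alpha,R)$. Put

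$$\Phi=\frac{\phi_s}{\phi_s'(0)}-\frac{\phi_f}{\phi_f'(0)},\qquad D(\alpha,c,R)=\lambda\Phi(0).$$

The decaying solutions with $\phi'(0)=0$ are the multiples of $\Phi$. So $c$ is an eigenvalue exactly when $D=0$.

If also $\partial_cD\ne0$, the eigenvalue is algebraically simple. Indeed, a generalized eigenfunction solves the same inhomogeneous equation as $\partial_c\Phi$. It would differ from $\partial_c\Phi$ by a multiple of $\Phi$, which forces $\partial_cD=0$.

**Proposition 5.2.** *We have*

$$D=\frac\alpha\lambda-c+\lambda dT(z)+e_1=\lambda d\big(\kappa-K(z)\big)+e_1,\qquad|e_1|\lesssim\alpha|c|+L\alpha(\alpha+\delta)+\delta^{3/2}.\tag{5.4}$$

*If $c$ is real, $c\asymp\alpha$, and $\kappa$ is large, then $\ell_0\asymp\alpha^{-1}R^{-1/2}$ and*

$$\operatorname{Im}D=\frac\lambda{\sqrt{2\alpha cR}}-\frac{\pi b\,\alpha^2c^k}{\lambda^{k+4}}+e_2,\qquad|e_2|\lesssim(\alpha^{1/2}+\kappa^{-3/2})(\ell_0+\alpha^{k+2}).\tag{5.5}$$

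*Proof.* Formula (5.4) follows from (5.1)–(5.3).

In the range of (5.5) we have $\mu\lesssim1$. So $|\phi_s|\lesssim h$, $|\phi_s'|\lesssim1$ and $|\Delta\phi_s|\lesssim h/\rho$. By (5.2) and (5.3),

$$\mathcal G\omega_1(0)=\phi_s(0)+c=\alpha/\lambda+O(L\alpha^2).$$

Since $|(\mathcal G\omega_1)'|\lesssim L\alpha$ and $\phi_0(y_c)=0$, also $\phi_s(y_c)=\alpha/\lambda+O(L\alpha^2)$. Lemma 4.3 with $M=1$ gives

$$\lambda\operatorname{Im}\frac{\phi_s(0)}{\phi_s'(0)}=-\frac{\lambda\tau(0)}{|\phi_s'(0)|^2}=-\frac{\pi b\alpha^2c^k}{\lambda^{k+4}}+O\big(L\alpha^{k+3}+\delta\alpha^{k+1}+\delta^2+\alpha\ell_0\big).$$

These errors are acceptable, because $\delta^2\lesssim\alpha\ell_0$ and

$$\delta\alpha^{k+1}\asymp\alpha^{2(k+1)/3}\,\ell_0^{2/3}\,(\alpha^{k+2})^{1/3}\le\alpha^{2/3}(\ell_0+\alpha^{k+2}).$$

By (5.1) and (3.2), the fast mode contributes $\lambda(2\alpha cR)^{-1/2}\big(1+O(\kappa^{-3/2}+\delta^{1/2})\big)$. ∎

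Uniqueness and transversality require derivatives of the remainders. We get them from a dilation that fixes the wall and follows the critical layer.

**Lemma 5.3.** *Let $\partial$ be $\alpha\partial_\alpha$, $R\partial_R$ or $\alpha\partial_c$. If $\kappa\gtrsim1$ and $\operatorname{Re}c\asymp|c|\asymp\alpha$, then*

$$e_1=O(\alpha^{3/2}),\qquad\partial e_1=O(\alpha^{5/4}).$$

*If $c$ is real and $c\asymp\alpha\asymp R^{-1/(2k+6)}$, then*

$$e_2=O(\alpha^{k+5/2}),\qquad\partial e_2=O(\alpha^{k+9/4}).$$

*Proof.* In this region $\mu\asymp1$ and $L\asymp\log(1/\alpha)$. The bounds without derivatives follow from Proposition 5.2.

Consider the three parameter flows $\alpha\mapsto e^t\alpha$, $R\mapsto e^tR$ and $y_c\mapsto e^ty_c$, the last with $\operatorname{Im}c$ fixed. The third has generator $y_cU'(y_c)\partial_c$, and $y_cU'(y_c)\asymp\alpha$. We claim that along each flow

$$|\partial_t^jD|\le C_jL^{C_j}\qquad\text{for every }j.\tag{5.6}$$

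Keep the spaces $X_m,Y_m$ of the point $t=0$. For the third flow, use $\omega(e^ty)$ as the unknown. The first component of $\mathcal L$ then becomes

$$\big(U(e^ty)-U(e^ty_c)-i\operatorname{Im}c\big)\omega+i\delta^3(e^{-2t}\omega''-\alpha^2\omega)-U''(e^ty)\,e^t\!\int_y^\infty\frac{\sinh(e^t\alpha(s-y))}\alpha\,\omega(s)\,ds .$$

For the other two flows no change of variable is needed. In each case we get a family $\mathcal L_t$. For small $|t|$ its derivatives are bounded as follows.

- All $t$-derivatives of $U(e^ty)-U(e^ty_c)$ are $O(\min(|y-y_c|,1))=O(\rho)$, because each $(y\partial_y)^jU$ is bounded and Lipschitz.
- The viscous terms and their $t$-derivatives are uniformly bounded from $X_m$ to $Y_m$, because $\delta^3=\rho\ell^2$.
- All $t$-derivatives of the integral kernel are $O\big((s-y)e^{(\alpha+\gamma/2)(s-y)}\big)$. Such a kernel maps $m$ to $O(L\rho m)$, for $m=m_s$ and $m=m_f$.

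So $\mathcal L_t$ is smooth in operator norm, with derivatives $O(L)$. The $t$-derivatives of the source $f_0$ are bounded in $Y_{m_s}$. By Lemma 5.1, the $t$-derivatives at $0$ of $\omega_1$ and $\omega_f$ are $O(L^{C_j})$ in their spaces.

Hence the derivatives of $\phi_s(0)$ and $\phi_s'(0)$ are $O(L^{C_j})$, and those of $\phi_f(0)$ and $\phi_f'(0)$ are $O(L^{C_j}\ell_0)$. Since $|\phi_s'(0)|\asymp1$ and $|\phi_f'(0)|\asymp\ell_0$, this proves (5.6).

By (3.3), the explicit terms in (5.4) and (5.5) have bounded $t$-derivatives of every order. So $e_1$ and $e_2$ also satisfy (5.6). All these bounds hold for $|t|\le1$, after adjusting $\sigma$, $\eta_0$ and the implicit constants defining the region. Now use the interpolation inequality on $[-1,1]$,

$$|e'(0)|\le C_j\big(\|e\|_\infty+\|e\|_\infty^{1-1/j}\|e^{(j)}\|_\infty^{1/j}\big),$$

with $j$ large. ∎

## 6. Proof of Theorem 1

In the range of the theorem, $\delta\le n_0^{-1/3}$ and $\alpha\le R^{-\sigma}\le\delta^{\sigma}$. So Section 5 applies. Put

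$$\alpha_*=\Big(\frac{\lambda^{4k+11}}{2\pi^2b^2R}\Big)^{\frac1{2k+6}},\qquad s_*=\frac{\lambda^{3/2}}{\alpha_*\sqrt{2R}}=\frac{\pi b\,\alpha_*^{k+2}}{\lambda^{2k+4}},\qquad A=\frac\alpha{\alpha_*},\qquad\Gamma=\frac{\lambda c}{\alpha_*}.$$

**Step 1: location of the neutral modes.** By (5.4), every regular eigenvalue satisfies

$$|c-\alpha/\lambda|\lesssim\delta+L\alpha^2.\tag{6.1}$$

Take a sequence of regular neutral modes with $\delta\to0$ and $\alpha\le\delta^\sigma$.

If $\kappa$ stays bounded, then so does $z$, and $K(z)-\kappa\to0$. Lemma 3.1 gives $(\kappa,z)\to(\kappa_*,z_*)$.

If $\kappa\to\infty$, then $c\sim\alpha/\lambda$. Since $\operatorname{Im}D=0$, the ratio of the two main terms in (5.5) tends to $1$. So $(A,\Gamma)\to(1,1)$.

Thus, for small $\delta$, every such neutral mode lies in a prescribed neighbourhood of one of these two points.

**Step 2: the lower branch.** Near $(\kappa_*,z_*)$, Lemma 5.3 gives

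$$\frac D{\lambda d}=\kappa-K(z)+O(\alpha^{1/2}),$$

and the first derivatives of the remainder in $(\kappa,z,\log R)$ are $o(1)$. The map $(\kappa,z)\mapsto\kappa-K(z)$ from $\mathbb R^2$ to $\mathbb C$ has a nondegenerate zero at $(\kappa_*,z_*)$, because $\operatorname{Im}K'(z_*)\ne0$.

So for large $R$ there is exactly one neutral mode in a small fixed neighbourhood. It depends analytically on $R$, with $\kappa=\kappa_*+O(\alpha^{1/2})$ and $R\,d\kappa/dR=o(1)$. This defines $\alpha_-$ and proves (b) for it.

Here $\partial_cD\ne0$. At fixed $R$ the complex zero moves with $dz/d\kappa=1/K'(z_*)+o(1)$. Since $c=\lambda dz$ and $\partial_\alpha\kappa=4/(3\lambda^2d)$, we get the first formula in (c).

**Step 3: the upper branch.** For real $(A,\Gamma)$ near $(1,1)$,

$$\frac\lambda{\alpha_*}\operatorname{Re}D=A-\Gamma+O(\alpha_*^{1/2}),\qquad\frac1{s_*}\operatorname{Im}D=(A\Gamma)^{-1/2}-A^2\Gamma^k+O(\alpha_*^{1/2}).$$

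By Lemma 5.3 and (3.3), the first derivatives of the remainders in $(A,\Gamma,\log R)$ are $o(1)$. The limiting Jacobian at $(1,1)$ has rows $(1,-1)$ and $(-\frac52,-k-\frac12)$, so its determinant is $-(k+3)$. As in Step 2, there is exactly one neutral mode here. It defines $\alpha_+$ and satisfies (b).

At this point,

$$\partial_\alpha D=\frac{1+o(1)}\lambda-i\frac{s_*}{\alpha_*}\Big(\frac52+o(1)\Big),\qquad\partial_cD=-1+o(1)-i\frac{\lambda s_*}{\alpha_*}\Big(k+\frac12+o(1)\Big),$$

where every $o(1)$ is real. So the eigenvalue is simple, and

$$\partial_\alpha\operatorname{Im}c=-\operatorname{Im}\frac{\partial_\alpha D}{\partial_cD}\sim-(k+3)\frac{s_*}{\alpha_*}.$$

This completes (c).

**Step 4: counting.** Let $\mathcal N(\alpha)$ be the total multiplicity of the eigenvalues in the open half-disc. By (6.1), no eigenvalue lies on its circular boundary.

At $\alpha=n_0/R$, an eigenvalue would have $z$ bounded and $K(z)=O(\kappa+\delta^{1/2})$. This contradicts (3.3) when $n_0$ and then $R_0$ are large. So $\mathcal N(n_0/R)=0$.

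By Steps 1–3, $\mathcal N$ changes only at $\alpha_-$, where it increases by one, and at $\alpha_+$, where it decreases by one. This proves (a).

**Step 5: part (d).** Rouché's theorem, applied to (5.4) on a small disc about $z_*$, continues the simple zero to a fixed interval of $\kappa$ about $\kappa_*$. This gives $\theta$.

When $\kappa\to\infty$, Lemma 5.3 gives $\partial_cD=-1+o(1)$ for regular $c$ with $|c-\alpha/\lambda|\le\alpha/(2\lambda)$. For $\alpha_+\le\alpha\le B\alpha_+$, choose a real $c'\sim\alpha/\lambda$ with $\operatorname{Re}D(c')=0$. By (5.5), $|D(c')|\lesssim\ell_0=o(\delta)$. So $D$ has a unique simple zero within $O(\ell_0)$ of $c'$. By (a), the continued eigenvalue has $\operatorname{Im}c<0$ outside $[\alpha_-,\alpha_+]$.

Finally, when $\kappa\to\infty$, integrating $\partial_cD$ from $\operatorname{Re}c$ to $c$ gives $(1+o(1))\operatorname{Im}c=\operatorname{Im}D(\operatorname{Re}c)$. With (5.5), this is the formula in (d). ∎

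## 7. Proof of Theorem 2

Assume (H1) and (H2). We show that there are no other neutral modes. In the three propositions below $c$ is real, so $-C_0\le c<1$ and $\alpha\delta\le C_0$.

**Proposition 7.1.** *Fix $c_1<1$. If $\delta$ is small, every neutral mode with $c\le c_1$ satisfies $\alpha\le\delta^{1/(2k+7)}$.*

*Proof.* Normalize $\|\phi\|_\infty=1$. Write $\omega=\omega_D+\omega(0)\omega_b$, where $\mathcal A\omega_D=U''\phi$ and $\omega_D(0)=0$. Lemma 4.1 gives

$$|\omega_D|+\ell|\omega_D'|\lesssim e^{-\gamma y}/\rho.$$

The boundary conditions imply $\int e^{-\alpha y}\omega=0$. By Lemma 4.2, $|\omega(0)|\lesssim L/\ell_0$, and so $\|\omega\|_{L^1}\lesssim L$. After extension by zero, $\phi=-(2\alpha)^{-1}e^{-\alpha|\cdot|}*\omega$. Hence

$$\alpha\lesssim L,\qquad|\phi'|\lesssim L,\qquad\|\phi\|^2\gtrsim1/L.\tag{7.1}$$

Put $\varepsilon=\delta^{1/(k+3)}$. We first show that $|\phi(y_c)|\le\varepsilon$. This follows from (7.1) if $c<\delta$.

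If $c\ge\delta$, then $|\phi|\lesssim Lh$, and Lemma 4.1 gives $|\omega_D|\lesssim Lh/\rho$. Apply Lemma 4.3 to $\phi/(CL)$ with $M=1/\ell_0$. Since $\tau(0)=0$, $|U''(y_c)|\gtrsim c^k$ and $|\phi|\lesssim Ly$, we get $c^k|\phi(y_c)|^2\lesssim L^4\delta$. Also $|\phi(y_c)|\lesssim Lc$. So $|\phi(y_c)|^{k+2}\lesssim L^{k+4}\delta$, which gives the claim.

Let $\Omega=\{y>\varepsilon:\ |y-y_c|>\varepsilon\}$ and $F=\phi/(U-c)$. On $\Omega$ the bounds above give

$$|F|\lesssim L,\qquad|F'|\lesssim L/\varepsilon,\qquad\delta^3(|\omega|+|\omega'|)\lesssim\delta e^{-\gamma y}.$$

By (2.1), $p=(U-c)^2F'+i\delta^3\omega'$, and

$$(p\bar F)'=\alpha^2|\phi|^2+(U-c)^2|F'|^2+i\delta^3(\alpha^2\omega\bar F+\omega'\bar F').$$

At the boundary points of $\Omega$ we have $|\phi|\lesssim L\varepsilon$, so $|p\bar F|\lesssim L^2\varepsilon$. Integrating over $\Omega$ gives $\alpha^2\int_\Omega|\phi|^2\lesssim L^3\varepsilon$. The complement of $\Omega$ has measure at most $3\varepsilon$. With (7.1), we conclude that $\alpha^2\lesssim L^4\varepsilon$. ∎

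**Proposition 7.2.** *There is $c_1<1$ such that, for small $\delta$, there is no neutral mode with $c\ge c_1$.*

*Proof.* Fix $Y\ge1$ with $\sup_{[Y,\infty)}g''<2$, and take $c_1=U(Y+3)$. Put $W=c-U$, so that $W\asymp1$ on $[0,Y+2]$. Define $y_*$ by $W(y_*)=\delta$. By (H1), $y_*\lesssim L$.

Let $\zeta$ be a cutoff equal to $1$ on $[0,Y+1]$ and to $0$ beyond $Y+2$. Set

$$Z^2=\int\zeta^2(|\omega|^2+\delta^3|\nabla\omega|^2),\qquad Q^2=\int_{Y+1}^\infty(|\omega|^2+g|\nabla\omega|^2),$$

$$M=\sup_{[0,y_*]}|\omega|,\qquad N=\sup_{[0,Y+2]}|p|+\delta^2M .$$

We will show that $N=0$. Put $F=\phi/(U-c)$ and $G=F+i\delta^3\omega/W^2$ on $[0,y_*]$. Then (2.1) becomes

$$p'=\alpha^2W^2G,\qquad W^2G'=p+e,\qquad G(0)=i\delta^3\omega(0)/c^2,\tag{7.2}$$

where $e=2i\delta^3U'\omega/W=O(\delta^2M)$. In particular, $|\phi|\lesssim N$ on $[0,Y+2]$. The definition of $p$ then gives $\|\phi'\|_{L^2(0,Y+1)}\lesssim N+Z$.

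**Step 1: $Q\lesssim Z+N$.** Let $\chi$ be a cutoff equal to $0$ on $[0,Y]$ and to $1$ beyond $Y+1$. Multiply $\mathcal A\omega=U''\phi$ by $\chi g\bar\omega$, integrate, and take imaginary parts:

$$\delta^3\int\Big(\chi g|\nabla\omega|^2-\tfrac12(\chi g)''|\omega|^2\Big)=-\int\chi(1-U)\tau' .$$

By (2.2), $\delta^3\|\omega\|^2=\int(1-U)\tau'$. On $[0,Y+1]$ the equation gives $\tau'=\delta^3\operatorname{Re}(\bar\phi\Delta\omega)/W$. Add the two identities and integrate by parts twice:

$$\int\chi g|\nabla\omega|^2+\int\big(1-\tfrac12(\chi g)''\big)|\omega|^2=\operatorname{Re}\int\omega\,\Delta\Big(\frac{(1-\chi)(1-U)}W\bar\phi\Big).$$

The right side is $O(Z^2+N^2)$. So is the part of the second integral on the left over $[0,Y+1]$. The claim follows from the choice of $Y$.

**Step 2: the wall layer.** Multiply $\mathcal A\omega=U''\phi$ by $\zeta^2\bar\omega$ and integrate. Since $i\delta^3\omega'(0)=p(0)$,

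$$Z^2\lesssim\Big|\int\zeta^2(W|\omega|^2+i\delta^3|\nabla\omega|^2)\Big|\lesssim NZ+N|\omega(0)|+\delta^{3/2}ZQ .$$

The Sobolev inequality gives $\sup_{[0,Y+1]}|\omega|\lesssim\delta^{-3/4}Z$. By (H2), it also gives $\sup_{[Y+1,y_*]}|\omega|\lesssim L^CQ$. With Step 1, we obtain

$$Z+Q\lesssim\delta^{-3/4}N,\qquad M\lesssim\delta^{-3/2}N.\tag{7.3}$$

**Step 3: the pressure is small near $y_*$.** Write $\lessapprox$ and $\approx$ for bounds up to a factor $CL^C$. Let $\vartheta=\vartheta_0(W/\delta)$, where $\vartheta_0\ge0$ is a fixed nonzero bump function supported in $(1,2)$. Put $u=1-c+\delta$ and $s=\delta/u\in[\delta,1]$.

On $\Lambda=\{\delta\le W\le2\delta\}$ we have $1-U\asymp u$. So (H2) gives

$$U'\approx|U''|\approx u,\quad|U'''|\lessapprox u,\quad|\Lambda|\approx\int\vartheta\approx s,\quad|\vartheta'|\lessapprox s^{-1},\quad|\vartheta''|\lessapprox s^{-2},$$

and $\int_\Lambda(|\omega|+|\nabla\omega|)\lessapprox s^{1/2}Q$.

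The equation gives $F=\omega/U''-i\delta^3\Delta\omega/(WU'')$. Since $p=W^2F'+i\delta^3\omega'$,

$$\int\frac{\vartheta p}{W^2}=\int\vartheta\Big(\frac\omega{U''}\Big)'+i\delta^3\int\frac{\vartheta'}{WU''}\Delta\omega+i\delta^3\int\frac{\vartheta\omega'}{W^2}.$$

Integrate the term containing $\omega''$ by parts once, and use $s\ge\delta$ and $\alpha\delta\le C_0$. Each of the three integrals is then $\lessapprox s^{1/2}Q/u$. Also $\int\vartheta/W^2\approx s/\delta^2$. So the mean of $p$ with respect to the weight $\vartheta/W^2$ has modulus

$$\lessapprox\delta^2s^{-1/2}Q/u=\delta s^{1/2}Q\le\delta Q .$$

Let $p_1$ be any of $\pm\operatorname{Re}p$, $\pm\operatorname{Im}p$. It follows that $|p_1(y_1)|\lessapprox\delta Q$ for some $y_1\in\Lambda$. Note that $y_1>Y+2$.

**Step 4: maximum principle.** By (7.2),

$$W^2(p'/W^2)'=p''+\frac{2U'}Wp'=\alpha^2(p+e),\qquad|p'(0)|\le\alpha^2\delta^3M .$$

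Put $v=p_1-|p_1(y_1)|-\sup|e|-\alpha\delta^3Me^{-\alpha y}$. Since $U'/W>0$ on $[0,y_1]$, we have

$$W^2(v'/W^2)'\ge\alpha^2v,\qquad v'(0)\ge0,\qquad v(y_1)\le0 .$$

Multiplying by $v_+/W^2$ and integrating gives $v\le0$ on $[0,y_1]$. With (7.3), this yields

$$N\lesssim L^C\delta Q+\delta^2M\lesssim(L^C\delta^{1/4}+\delta^{1/2})N .$$

So $N=0$ for small $\delta$. Then $\phi$ vanishes near the wall, and hence everywhere. ∎

**Proposition 7.3.** *Assume (H3) and fix $n_0$. For large $R$ there is no neutral mode with $\alpha R\le n_0$.*

*Proof.* Suppose there is a sequence of such modes with $R\to\infty$. Then $\alpha\to0$. By (2.3), we may assume that $\delta$ converges to a positive finite limit and that $c$ converges to a limit at most $1$.

Normalize $\|\omega\|=1$. Then $\|\phi''\|\le1$, $|\phi'|\le y^{1/2}$ and $|\phi|\le y^{3/2}$. By (2.2), $\int U'\tau=\delta^3$ and $(1-c)\|\phi'\|^2\lesssim1$. So a subsequence converges in $C^1_{\rm loc}$, and the limit is nonzero by dominated convergence. Keep the notation $\phi,c,\delta$ for the limits.

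The limit solves the equation with $\alpha=0$. By (2.1), $v=\phi'$ satisfies

$$(U-c)v-U'\phi+i\delta^3v''=p,\qquad\phi(0)=v(0)=0,$$

where $p$ is a constant. Also $v'\in L^2$ and $(1-c)v\in L^2$. Thus $i\delta^3v''-p\in L^2$, and $v'\in L^2$ forces $p=0$.

It follows that $i\delta^3v''+(1-c)v$ decays exponentially. Hence $v'$ decays exponentially, both when $c<1$ and when $c=1$. So $v'\in L^1$ and $v$ is bounded. Also $v''(0)=0$, and therefore $v'(0)\neq0$ by uniqueness for the ODE.

Put $F=v/U'$ and $\Xi=F'$. We have the identity

$$\Big(\frac{(U'F)''}{U'}\Big)'=\mathcal B\Xi+V'F,\qquad\mathcal B\Xi:=\Xi''+\Big(\frac{2U''}{U'}\Xi\Big)'+V\Xi.\tag{7.4}$$

Dividing the equation for $v$ by $U'$ and differentiating gives

$$\mathcal B\Xi+V'F=i\delta^{-3}(U-c)\Xi .$$

The coefficient on the right is purely imaginary. So Kato's inequality gives $\mathcal B|\Xi|\ge-|V'||F|$ in the sense of distributions.

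Let $\tilde F=\int_0^y|\Xi|\ge|F|$ and $\tilde v=U'\tilde F$. Applying (7.4) to $\tilde F$ gives

$$(\tilde v''/U')'\ge(V'-|V'|)\tilde F=-w\tilde v .$$

Since $\Xi(0)\ne0$, the function $\tilde v$ is smooth near $0$. It satisfies $\tilde v(0)=0$, $\tilde v'(0)>0$, and

$$\tilde v''(0)=\operatorname{Re}\big(v''(0)\overline{\Xi(0)}\big)/|\Xi(0)|=0.$$

Therefore $\tilde v''\ge-U'\int_0^yw\tilde v$.

Put $\psi(y)=1-\int_y^\infty(s-y)w(s)(1-U(s))\,ds$. By (H3), $0<\psi(0)\le\psi\le1$. Also $\psi'\ge0$ and $\psi''=-w(1-U)$. For every $X>0$,

$$\int_0^X(\psi\tilde v''-\psi''\tilde v)\ge-\int_0^Xw\tilde v\,\big(U(X)-U\big)+\int_0^Xw\tilde v\,(1-U)\ge0 .$$

Hence $\tilde v'(X)\ge\psi(0)\tilde v'(0)>0$ for all $X$, so $\tilde v$ is unbounded.

On the other hand, $|\Xi|\le|v'|/U'+|v|(1/U')'$, and $U'$ decreases. So $\tilde v\le\|v'\|_{L^1}+\|v\|_\infty$. This is a contradiction. ∎

**End of the proof of Theorem 2.** Take $c_1$ from Proposition 7.2. By Propositions 7.1 and 7.2, every neutral mode with small $\delta$ is regular and satisfies $\alpha\le\delta^{1/(2k+7)}$. Steps 1–3 of Section 6 then show that, for large $n_0$ and $R$, the only neutral modes with $\alpha R\ge n_0$ are the two found there. Under (H3), Proposition 7.3 removes the restriction $\alpha R\ge n_0$.

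By (2.3), the unstable eigenvalues stay in a bounded set, and there are none when $\alpha^2>C_0^3R$. Their total multiplicity changes only at the two simple transversal crossings. It is therefore $1$ on $(\alpha_-,\alpha_+)$ and $0$ elsewhere in the stated range. ∎

## 8. Proof of Corollary 3

We check (H1)–(H3) for the Blasius profile.

**(H1).** We have $U'=\lambda\exp(-\frac12\int_0^yf)$ with $\lambda>0$. So $0<U<1$ and $f>0$ for $y>0$, and $f\sim y$ at infinity. All derivatives of $U-1$ have Gaussian decay. Also $U''=-\frac12fU'=-\frac14\lambda^2y^2+O(y^5)$. Thus (H1) holds with $k=2$ and $b=\lambda^2/4$.

**(H2).** Clearly $U''<0$ on $(0,\infty)$. Put

$$r(y)=\frac{1-U}{U'}=\int_0^\infty\exp\Big(-\frac12\int_y^{y+s}f\Big)ds .$$

Then $r\sim2/y$. Since $f'$ and $f''$ are bounded, differentiation under the integral gives $r',r''\to0$. We have $g=2r/f$, so $g''\to0$. Finally, $V=U'''/U'=f^2/4-U/2$. These formulas give (H2).

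**(H3).** Here $V'=\frac12(fU-U')$, so $w=(1-fU/U')_+$. Concavity gives $U\ge yU'$ and $f\ge yU/2$. Hence $w\le(1-y^2U/2)_+$.

We need a lower bound for $U(2)$. Integration by parts gives $\int U(1-U)=\int fU'=2\lambda$. Since $U'\le\lambda$,

$$2\lambda\ge\frac1\lambda\int U(1-U)U'=\frac1{6\lambda},$$

so $\lambda>0.28$. Since $f\le\lambda y^2/2$,

$$U(2)\ge\lambda\int_0^2e^{-\lambda y^3/12}dy=\lambda^{2/3}\int_0^{2\lambda^{1/3}}e^{-s^3/12}ds .$$

This lower bound increases with $\lambda$. At $\lambda=0.28$ it is at least $0.56-0.28^2/3>1/2$.

Therefore $w=0$ for $y\ge2$, and concavity gives $U\ge y/4$ on $[0,2]$. So

$$\int_0^\infty y(1-U)w\,dy\le\int_0^2y\Big(1-\frac y4\Big)\Big(1-\frac{y^3}8\Big)dy=\frac{13}{15}<1 .$$

Theorems 1 and 2, with $k=2$ and $b=\lambda^2/4$, give the corollary. ∎

**Other profiles.** For $U=1-e^{-y}$ we have $g=V=1$. For $U=\tanh y$ we have $g=1/(2U(1+U))$ and $V=6U^2-2$. In both cases $w=0$ and (H1)–(H3) hold. The upper branches are $\alpha_+\sim(2\pi^2R)^{-1/6}$ and $\alpha_+\sim(8\pi^2R)^{-1/8}$ respectively.
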